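\documentclass[11pt]{article}
\usepackage[scale=0.72]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\RM}{\mathbb{R}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\CM}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\h}{\hbar}
\newcommand{\Cinf}{C^\infty}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\negl}{O(k^{-\infty})}
\newcommand{\bF}{\mathbf{F}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\newtheorem{rema}[theo]{Remark}

\title{Isospectral quantum integrable systems\\ on exotic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct infinitely many quantum integrable systems with two
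degrees of freedom which have the same joint spectrum, and whose phase
spaces are simply connected, homeomorphic and pairwise non
diffeomorphic. The operators are Berezin--Toeplitz operators and all
classical singularities are non-degenerate. This disproves, for such
operators, the inverse spectral conjecture for non-degenerate
integrable systems. We also show that any finite list of finitely
presented groups occurs as the list of fundamental groups of an
isospectral family, and that neither connected fibers nor a global
Hamiltonian circle action forces isospectral families to be finite.

The analytic result behind these examples is that Luttinger surgery
along Liouville tori can be quantized so as to preserve the whole
joint spectrum, with multiplicities.
\end{abstract}

\section{Introduction}

This paper is about how much of a phase space can be heard in the
joint spectrum of a quantum integrable system. Such a system is a
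family of commuting selfadjoint operators, depending on a
semiclassical parameter, whose principal symbols form a Liouville
integrable system $F:M\to\RM^n$. Pelayo and V\~u Ng\d{o}c conjectured
that the joint spectrum determines $(M,\omega,F)$ up to isomorphism
\cite[Conjecture 3.4]{PV}. Sepe and V\~u Ng\d{o}c gave the conjecture
a precise scope: \emph{among systems with non-degenerate
singularities, the asymptotics of the joint spectrum determine the
symplectic manifold and the principal symbols}
\cite[Conjecture 6.10]{SV}.

Two theorems support this statement. Charles, Pelayo and V\~u
Ng\d{o}c proved it for toric systems \cite{CPV}. Le Floch and V\~u
Ng\d{o}c proved it for simple semitoric systems, by computing all
their symplectic invariants from the spectrum \cite{LV}. Both classes
exclude hyperbolic singularities, which occur in many of the classical
integrable systems of mechanics. We show that, once these
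singularities are allowed, the spectrum does not determine the
manifold $M$, even up to finitely many choices and even if its
homeomorphism type is given.

\begin{theo}[Theorem~\ref{theo:main}, item 1]\label{theo:intro}
The elliptic surface $E(4)$, and infinitely many pairwise non
diffeomorphic manifolds homeomorphic to it, carry integrable systems
with non-degenerate singularities which admit Berezin--Toeplitz
quantizations with the same joint spectrum.
\end{theo}

\begin{coro}
The inverse spectral conjecture for non-degenerate integrable systems
fails for Berezin--Toeplitz operators on closed, simply connected
symplectic four-manifolds.
\end{coro}

The singular fibers in these examples are of the simplest kind. The
image of $F$ is a disc, the critical values form $48$ points and four
concentric circles, and no fiber contains more than one critical
orbit. The same method gives three further results, all for
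non-degenerate systems in dimension four.
\begin{enumerate}
\item Any finite list of finitely presented groups is realized by the
fundamental groups of an isospectral family.
\item There are isospectral systems with \emph{connected fibers} on
infinitely many manifolds with distinct homotopy types.
\item There are infinitely many isospectral, non isomorphic systems on
$S^2\times\T^2$ which satisfy all the axioms of a semitoric system
except the absence of hyperbolic singularities. Thus the theorem of
\cite{LV} has no analogue for the hypersemitoric systems of \cite{HP},
in the quantization used here.
\end{enumerate}

Our examples are related to each other by Luttinger surgeries
\cite{Lu,ADK} along Liouville tori. This operation belongs to Zung's
integrable surgery \cite{Zu2}: it keeps the action variables and
changes the way tori are glued together, that is, the Chern class of
Duistermaat \cite{Du}. Since Bohr--Sommerfeld rules are local in the
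actions, one may suspect that the change is inaudible; see
\cite[Section 7]{BMMT} for related questions. We prove this in
Theorem~\ref{theo:surgery}. The proof needs no description of the
spectrum near critical values. Instead we add an auxiliary toric
manifold, on which the surgery has no spectral effect, and exchange
pieces of the two manifolds by the rotation trick used for excision
in index theory.

The smooth manifolds that appear are of a known type. They are
variants of the link surgery manifolds of Fintushel and Stern
\cite{FS} and of McMullen and Taubes \cite{MT}, and the use of
rational elliptic surfaces to impose relations in the fundamental
group is due to Gompf \cite{Go}. Our contribution is to equip them
with non-degenerate integrable systems and with isospectral
quantizations.

The paper is organized as follows.
\begin{itemize}
\item Section~\ref{sec:classical} describes the classical systems and
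the surgery.
\item Section~\ref{sec:quantum} defines quantum integrable systems and
states the results precisely.
\item Section~\ref{sec:spectrum} proves that the surgery preserves the
joint spectrum.
\item Section~\ref{sec:sums} constructs the main examples and computes
their topological invariants.
\item Section~\ref{sec:example} treats an explicit example with a
circle action.
\item The Appendix collects what we need about Berezin--Toeplitz
operators.
\end{itemize}

\begin{rema}
Surgery does not respect complex structures. We therefore use the
standard Berezin--Toeplitz quantization of closed symplectic
manifolds \cite{MM,Ch}, which depends on an almost complex structure
and is the holomorphic quantization of \cite{CPV,LV} when that
structure is integrable. We do not claim that our examples can be made
K\"ahler. The fibers in Theorem~\ref{theo:intro} have up to four
components, and we do not know whether that theorem holds with
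connected fibers.
\end{rema}

\section{Integrable systems and Luttinger surgery}\label{sec:classical}

\subsection{Symplectic preliminaries}

Let $(M,\omega)$ be a closed connected symplectic four-manifold.
Hamiltonian vector fields are defined by $df+\omega(X_f,\cdot)=0$, and
$\{f,g\}=X_fg$. A \emph{prequantum bundle} is a Hermitian line bundle
$L\to M$ with a connection of curvature $-i\omega$.

An \emph{integrable system} is a smooth map $F:M\to\RM^2=\CM$ whose
components Poisson commute and are almost everywhere independent. It
is \emph{non-degenerate} if all its critical points are, in the usual
sense \cite{SV}; the linearized singularities are then products of
regular, elliptic, hyperbolic and focus-focus blocks.

A \emph{leaf} is a connected component of a fiber of $F$. A set is
\emph{saturated} if it is a union of leaves, and a function is
\emph{basic} if it is constant on leaves. A leaf without critical
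point is a \emph{Liouville torus}. It has a neighborhood with
action-angle coordinates
\[
(\theta,I)\in\T^2\times B,\qquad \T^2=(\RM/2\pi\ZM)^2,\qquad
\omega=dI_1\wedge d\theta_1+dI_2\wedge d\theta_2,
\]
in which $F$ depends only on $I$. The translations in $\theta$ are
canonical up to an automorphism of $\T^2$; we call them the
\emph{local torus action}. Two prequantum bundles differ by a flat
bundle. So, after adding constants to the actions, we may assume that
$L$ is trivial on $\T^2\times B$, with connection
$d-i\,I\cdot d\theta$.

The components of the preimages of small discs form a basis of
neighborhoods of any leaf. On such a component, a bump function of $F$
extends by zero to a smooth basic function. Hence every compact
saturated set has smooth basic cutoff functions supported in any
given neighborhood.

\subsection{Locally symmetric systems}

\begin{defi}\label{defi:sym}
An integrable system is \emph{locally symmetric} if its singular
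leaves are covered by pairwise disjoint saturated open sets
$V_1,\dots,V_q$, on each of which
\[
F=G_\alpha(J_\alpha,H_\alpha).
\]
Here $J_\alpha$ is a real or circle valued function which generates a
circle action on $V_\alpha$, the real function $H_\alpha$ is
invariant under this action, and $G_\alpha$ is smooth.
\end{defi}

A focus-focus leaf has a neighborhood of this kind \cite{Zu1}. On the
Liouville tori contained in $V_\alpha$, the forms $dJ_\alpha$ and
$dH_\alpha$ span the same plane as the components of $dF$. Thus
$J_\alpha$ and $H_\alpha$ are basic there, and the circle acts through
the local torus action.

\begin{ex}\label{ex:main}
Let $M=S^2\times\T^2$, with the area form of the unit sphere and the
form $dx\wedge dy/2\pi$. Let $J$ be the height function of $S^2$ and
\[
H=\cos x+\kappa(J)\cos y,
\]
where $\kappa$ is smooth, positive, equal to $2$ near $0$ and to
$1/2$ near $\pm1$. For each value of $J$, $H$ is a Morse function on
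$\T^2$. Hence $F=(J,H)$ is non-degenerate. It is locally symmetric,
with $V_1=M$, and $M$ has a prequantum bundle.
\end{ex}

\subsection{Surgery along a Liouville torus}\label{sec:surgery}

Let $\Lambda=\{I=I^0\}$ be a Liouville torus, with coordinates and
trivialization as above. For $\delta$ small, set
\[
W=\{|I-I^0|<2\delta\},\qquad O=M\setminus\{|I-I^0|\leq\delta\},\qquad
C=O\cap W.
\]
Let $\vartheta(I)$ be the argument of $I-I^0$. Given $m\in\ZM^2$,
consider for $I\neq I^0$ the multivalued function
$S(I)=(m\cdot I)\,\vartheta(I)$. Its gradient is well defined modulo
$2\pi\ZM^2$, so we may put
\begin{equation}\label{eq:Phi}
\Phi(\theta,I)=(\theta+\nabla S(I),I)
=\big(\theta+m\vartheta+(m\cdot I)\nabla\vartheta,\ I\big).
\end{equation}
We have $\Phi^*(I\cdot d\theta)=I\cdot d\theta+d(I\cdot\nabla S-S)$,
and $I\cdot\nabla S-S=(m\cdot I)\,I\cdot\nabla\vartheta$ is single
valued. Therefore $\Phi$ is symplectic and lifts to a
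$\T^2$-equivariant automorphism of the prequantum bundle.

Let $W'$ be a second copy of $W$. Glue it to $O$ by the map $\Phi$ on
$C$. This gives a closed symplectic manifold $M_m=O\cup W'$ with a
prequantum bundle. Since $\Phi$ preserves $I$, the map $F$ defines an
integrable system $F_m$ on $M_m$, with the same singular leaves as
$F$. This is Luttinger surgery along $\Lambda$. Given distinct
Liouville tori $\Lambda_1,\dots,\Lambda_s$ and $m\in(\ZM^2)^s$, we
use the same notation $(M_m,F_m)$ for the result of the $s$ surgeries,
performed in disjoint neighborhoods.

\begin{lemm}[see \cite{ADK}]\label{lemm:twist}
Assume that an open subset of $M$ is a symplectic product of a
cylinder, with action-angle coordinates $(J,\theta_1)$, and a surface
$\Sigma$, and that the leaves there are those of $(J,h)$ for a
function $h$ on $\Sigma$. Let $\gamma$ be a regular level circle of
$h$, and let $n\in\ZM$. There is a surgery along
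$\{J_0\}\times S^1\times\gamma$ whose result is obtained, up to a
diffeomorphism respecting $F$, by cutting the product along a level
of $J$ close to $J_0$ and regluing by
$\mathrm{id}_{S^1}\times\tau_\gamma^n$. Here $\tau_\gamma$ is a Dehn
twist along $\gamma$ which preserves $h$.
\end{lemm}

\begin{proof}
Take $I_1=J$, let $(I_2,\theta_2)$ be action-angle coordinates for $h$
near $\gamma$, and let $m=(0,\pm n)$. The fibration $F_m$ depends, up
to diffeomorphism, only on the homotopy class of the loop of
translations in \eqref{eq:Phi}. We may thus drop the term
$(m\cdot I)\nabla\vartheta$, replace the disc in the $I$-plane by a
rectangle, and let $\vartheta$ make its whole turn along one side
$\{J=\text{const}\}$. The gluing map is then the identity on three
sides, and $\tau_\gamma^n$ on the fourth for the appropriate sign.
\end{proof}

\section{Quantum integrable systems}\label{sec:quantum}

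Fix a prequantum bundle $L$ and an almost complex structure $j$
compatible with $\omega$. For $k\geq1$, let $\mathcal H_k$ be the
kernel of the spin$^c$ Dirac operator on
$\Lambda^{0,\bullet}\otimes L^k$, and let $\Pi_k$ be the orthogonal
projector onto it. A \emph{Berezin--Toeplitz operator} is a sequence
of endomorphisms of $\mathcal H_k$ of the form
\[
\Pi_kf(\cdot,k)\Pi_k+\negl,\qquad
f(\cdot,k)\sim f_0+k^{-1}f_1+\cdots\ \text{ in }\Cinf(M),
\]
where the remainder is measured in operator norm. Its \emph{symbol} is
the formal series $f=\sum\h^\ell f_\ell$, and $f_0$ is its
\emph{principal symbol}. We write $\Op_k(f)$ for any operator with
symbol $f$, and $\star$ for the induced product of symbols.

\begin{defi}
A \emph{quantization} of an integrable system $F$ is a pair
$(A_k,B_k)$ of exactly commuting selfadjoint Berezin--Toeplitz
operators, for some $L$ and $j$, whose principal symbols are the
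components of $F$. Its \emph{joint spectrum} is the spectrum of the
normal operator $\bF_k=A_k+iB_k$, counted with multiplicities. A
family of integrable systems is \emph{isospectral} if one can choose a
quantization of each member so that any two of them have the same
joint spectrum for all sufficiently large $k$.
\end{defi}

\begin{theo}\label{theo:surgery}
Let $(M,\omega,F)$ be a locally symmetric integrable system with a
prequantum bundle, and let $\Lambda_1,\dots,\Lambda_s$ be distinct
Liouville tori. If the surgeries are performed in small enough
neighborhoods of these tori, the family $(M_m,F_m)$,
$m\in(\ZM^2)^s$, is isospectral.
\end{theo}

Our main result is the following.

\begin{theo}\label{theo:main}
For each of the properties below, there is an isospectral family of
non-degenerate integrable systems $(M_n,\omega_n,F_n)$ on closed
connected four-manifolds with that property.
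\begin{enumerate}
\item The manifolds $M_n$, $n\geq0$, are homeomorphic to $M_0=E(4)$
and pairwise non diffeomorphic. Every fiber of $F_n$ contains at most
one critical orbit.
\item The groups $\pi_1(M_1),\dots,\pi_1(M_N)$ are arbitrarily
prescribed finitely presented groups.
\item The family is infinite, all fibers are connected, and the groups
$\pi_1(M_n)$ are pairwise non isomorphic.
\item The family is infinite, $M_n$ is diffeomorphic to
$S^2\times\T^2$, and the first component $J_n$ of $F_n$ generates an
effective Hamiltonian circle action. For $n\neq n'$, no homeomorphism
$M_n\to M_{n'}$ carries $J_n$ to $J_{n'}$ and leaves to leaves.
\end{enumerate}
\end{theo}

Theorem~\ref{theo:surgery} is proved in Section~\ref{sec:spectrum}. It
reduces Theorem~\ref{theo:main} to the construction of classical
systems related by surgeries. The four items then follow from
Propositions~\ref{prop:exotic}, \ref{prop:groups},
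\ref{prop:connected} and \ref{prop:circle} respectively.

\section{The joint spectrum under surgery}\label{sec:spectrum}

We use two constructions from the Appendix. If the flow of $J$
preserves $j$ on an open set, there is on that set a canonical real
symbol $\hat J=J+O(\h)$ which $\star$-commutes with all functions
invariant under this flow (Lemma~\ref{lemm:moment}). If $a_1,a_2$ are
commuting real symbols, then $G(a_1,a_2)$ is defined for every smooth
function $G$ (Lemma~\ref{lemm:calculus}). We call a symbol
\emph{normal} if its real and imaginary parts $\star$-commute, and
\emph{basic} if all its coefficients are.

\subsection{Commuting operators}

\begin{lemm}\label{lemm:basic}
Let $j$ be $\T^2$-invariant on an action-angle chart $\T^2\times B$.
The basic symbols on this chart are exactly the series $G_\h(\hat I)$,
with $\hat I=(\hat I_1,\hat I_2)$ and $G_\h\in\Cinf(B)[[\h]]$. In
particular they commute with each other.
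\end{lemm}

\begin{proof}
The product $\star$ and the symbols $\hat I_1,\hat I_2$ are
$\T^2$-invariant. Hence $\hat I_1$ and $\hat I_2$ commute, and
$G(\hat I)$ is basic, with principal symbol $G(I)$. The coefficients
of $G_\h$ are then found one by one.
\end{proof}

\begin{prop}\label{prop:normal}
In the situation of Theorem~\ref{theo:surgery}, there is a compatible
$j$, invariant under the local torus action near each $\Lambda_l$, for
which there exists a normal symbol $\hat F=F+O(\h)$ on $M$.
\end{prop}

\begin{proof}
Choose basic functions $\psi_\alpha\in C_c^\infty(V_\alpha;[0,1])$,
equal to $1$ near the singular leaves in $V_\alpha$ and to $0$ near
the $\Lambda_l$. By averaging, choose a Riemannian metric $g_0$ on the
union of the Liouville tori which is invariant under the local torus
action, and a circle invariant metric $g_\alpha$ on each $V_\alpha$.
The metric
\[
g=\Big(1-\sum_\alpha\psi_\alpha\Big)g_0+\sum_\alpha\psi_\alpha g_\alpha
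\]
is circle invariant on each $V_\alpha$, and torus invariant on
$V_0=M\setminus\bigcup\supp\psi_\alpha$. The structure $j$ obtained
from $\omega$ and $g$ by polar decomposition has the same invariance.

On $V_\alpha$ the symbols $\hat J_\alpha$ and $H_\alpha$ commute. So
$\hat F_\alpha=G_\alpha(\hat J_\alpha,H_\alpha)$ is a normal symbol
with principal symbol $F$. When $J_\alpha$ is circle valued we use
local real lifts; the result does not depend on the lift, because
$G_\alpha$ is periodic and $\widehat{J+c}=\hat J+c$. On
$V_\alpha\cap V_0$ the symbol $\hat F_\alpha$ is torus invariant, that
is, basic.

Choose basic functions $\psi'_\alpha\in C_c^\infty(V_\alpha)$ equal to
$1$ near $\supp\psi_\alpha$, and set, with ordinary products,
\[
\hat F=F+\sum_\alpha\psi'_\alpha\,(\hat F_\alpha-F).
\]
Near $\supp\psi_\alpha$ this is the normal symbol $\hat F_\alpha$. On
$V_0$ it is basic, hence normal by Lemma~\ref{lemm:basic}.
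\end{proof}

\begin{lemm}\label{lemm:exact}
Every normal symbol is the symbol of a Berezin--Toeplitz operator
which is normal for every $k$.
\end{lemm}

\begin{proof}
Quantize the real and imaginary parts by selfadjoint operators. Their
commutator is $\negl$. By a theorem of Kachkovskiy and Safarov
\cite{KS}, any two Hermitian matrices $A,B$ are within
$c\,\|[A,B]\|^{1/2}$, in operator norm, of two commuting Hermitian
matrices, where $c$ is a universal constant. This correction is
$\negl$, so it does not change the symbols.
\end{proof}

We now fix $j$, $\hat F$, and a normal operator $\bF_k$ with symbol
$\hat F$. We also fix the surgery neighborhoods, so that $j$ is torus
invariant near their closures. None of these choices depends on $m$.
Given $m$, we shall quantize $F_m$ with the spectrum of $\bF_k$. To
lighten notation we write the proof for one torus. For several tori,
replace $W$, $C$ and the manifold $Q$ below by disjoint unions.

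Write $M'=M_m=O\cup W'$. Keep $j$ on $O$. As $\Phi$ is equivariant, we
can extend it to a $\T^2$-invariant structure on $W'$. By
Lemma~\ref{lemm:basic}, $\hat F=G_\h(\hat I)$ on $W$, where we may
take $G_\h\in C_c^\infty(\RM^2)[[\h]]$. Define
\[
\hat F'=\hat F\ \text{ on }O,\qquad \hat F'=G_\h(\hat I)\ \text{ on }W'.
\]
The two definitions agree on $C$, since $\star$ and $\hat I$ depend
only on the local data. Thus $\hat F'$ is a normal symbol on $M'$ with
principal symbol $F_m$. Let $\bF'_k$ be a normal operator with this
symbol.

\subsection{A toric model}

Let $Q=S^2\times S^2$ be the toric manifold whose momentum map $I$ has
image $[-R,R]^2$, with $R$ a large integer. Then $W$, together with
its prequantum bundle, is an invariant open subset of $Q$. Extend $j$
from $W$ to an invariant structure on $Q$. Let
$P=Q\setminus\{|I-I^0|\leq\delta\}$, and let $Q'$ be the result of the
same surgery on $Q$. We now have four manifolds,
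\begin{equation}\label{eq:four}
M=O\cup W,\qquad M'=O\cup W',\qquad Q=P\cup W,\qquad Q'=P\cup W',
\end{equation}
each made of two pieces which meet along a copy of $C$. The torus acts
on all of $Q$ and $Q'$, so the symbol $G_\h(\hat I)$ is globally
defined on both.

\begin{lemm}\label{lemm:toric}
There are normal operators $\mathbf G_k$ on $Q$ and $\mathbf G'_k$ on
$Q'$, both with symbol $G_\h(\hat I)$, which have the same spectrum
for large $k$.
\end{lemm}

\begin{proof}
For large $k$, the $\T^2$-modules $\mathcal H_k(Q)$ and
$\mathcal H_k(Q')$ are the equivariant indices of the Dirac operators.
All fixed points lie in the common piece $P$. By the fixed point
formula for the equivariant index, the two modules are isomorphic.

On either manifold, the operators $K_{I_1},K_{I_2}$ of
Lemma~\ref{lemm:moment} have symbols $\hat I_1,\hat I_2$. They act on
the weight space of $\nu\in\ZM^2$ by $y=\nu/k$, and $y$ stays in a
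bounded set. For a smooth function $G$, Taylor's formula gives
$G(u)=G(y)+\sum_aG_a(u;y)(u_a-y_a)$ with $G_a$ smooth in $(u,y)$.
Hence
\[
G(\hat I)=G(y)+\sum_{a=1}^2G_a(\hat I;y)\star(\hat I_a-y_a).
\]
It follows that $\Op_k(G(\hat I))e=G(\nu/k)e+\negl$ for unit vectors
$e$ of weight $\nu$, uniformly in $e$ and $\nu$. Let $G(\cdot,k)$ be a
Borel sum of $G_\h$, and let $\mathbf G_k$ and $\mathbf G'_k$ act on
the weight space of $\nu$ by the scalar $G(\nu/k,k)$. Since the
dimensions are $O(k^2)$, the last estimate shows that these operators
have symbol $G_\h(\hat I)$.
\end{proof}

\subsection{End of the proof}

\begin{lemm}[excision]\label{lemm:excision}
For large $k$ there is a unitary map
$U_k:\mathcal H_k(M)\oplus\mathcal H_k(Q')\to
\mathcal H_k(M')\oplus\mathcal H_k(Q)$ such that
\[
U_k(\bF_k\oplus\mathbf G'_k)U_k^*=\bF'_k\oplus\mathbf G_k+\negl.
\]
\end{lemm}

\begin{proof}
By \eqref{eq:four}, the disjoint unions $M\sqcup Q'$ and $M'\sqcup Q$
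consist of the same four pieces $O,P,W,W'$. On each piece, the
geometric data are the same on both sides, and so are the symbols of
the two direct sums. Each union contains two copies of $C$; we list
first the one in $O$, then the one in $P$.

Let $\beta$ be a real basic function on $C$, equal to $0$ near the
outer end $|I-I^0|=2\delta$ and to $\pi/2$ near the inner end. Let
$c=\cos\beta$ and $s=\sin\beta$, in the sense of
Lemma~\ref{lemm:calculus}. These are real basic symbols with
$c\star c+s\star s=1$. So the matrix symbol
\[
\rho=\begin{pmatrix}c&-s\\ s&c\end{pmatrix}
\]
is $\star$-unitary, and it commutes with $G_\h(\hat I)$ by
Lemma~\ref{lemm:basic}. It is the identity near the outer end. Near
the inner end it exchanges the two copies of $C$, with one change of
sign. Take a Borel sum of $\rho$ with the same constant values near
the ends. It extends to a map $\rho_k$ from sections over $M\sqcup Q'$
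to sections over $M'\sqcup Q$, equal to the identity on
$O\setminus C$, $P\setminus C$ and $W\setminus C$, and to minus the
identity on $W'\setminus C$.

Let $\Pi_k,\Pi'_k$ be the projectors of the two unions, and
$\tilde U_k=\Pi'_k\rho_k\Pi_k$. We claim that, modulo $\negl$,
\begin{equation}\label{eq:excision}
\tilde U_k^*\tilde U_k=1,\qquad \tilde U_k\tilde U_k^*=1,\qquad
\tilde U_k(\bF_k\oplus\mathbf G'_k)=(\bF'_k\oplus\mathbf G_k)\tilde U_k.
\end{equation}
The kernels of the projectors are negligible off the diagonal. By a
partition of unity, it is enough to check \eqref{eq:excision} on
sections supported in the two copies of a small ball of $C$, or in a
small ball near which $\rho_k$ is $\pm1$ on one of the four pieces.
Near such a set $\Pi_k$ and $\Pi'_k$ agree modulo $\negl$, by property
(A2) of the Appendix. All compositions are therefore computed by
$\star$. In the second case \eqref{eq:excision} is immediate. In the
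first it follows from the properties of $\rho$, since the direct sums
have the scalar symbol $G_\h(\hat I)$ on the two copies of $C$.

Finally, take $U_k=\tilde U_k(\tilde U_k^*\tilde U_k)^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:surgery}]
Let $\mathcal S$ and $\mathcal S'$ be the lists of eigenvalues of
$\bF_k$ and $\bF'_k$, and let $\mathcal E$ be the common list of
eigenvalues of $\mathbf G_k$ and $\mathbf G'_k$. By the
Hoffman--Wielandt inequality \cite{HW}, the eigenvalues of two normal
matrices can be paired so that the distance in each pair is at most
the Hilbert--Schmidt norm of the difference of the matrices. The
dimensions are $O(k^2)$, so Lemma~\ref{lemm:excision} gives a
bijection
\[
\sigma:\mathcal S\sqcup\mathcal E\to\mathcal S'\sqcup\mathcal E
\]
which moves every eigenvalue by at most $\varepsilon_k=\negl$.

Starting from an element of $\mathcal S$, apply $\sigma$ repeatedly
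until it reaches $\mathcal S'$. As $\sigma$ is injective, this takes at
most $\#\mathcal E+1$ steps and defines a bijection
$\mathcal S\to\mathcal S'$. That bijection moves eigenvalues by
$O(k^2\varepsilon_k)=\negl$. Now keep an orthonormal eigenbasis of
$\bF'_k$, and replace each eigenvalue by the corresponding element of
$\mathcal S$. The new operator is normal and differs from $\bF'_k$ by
$\negl$. It is therefore a quantization of $F_m$, and its spectrum is
that of $\bF_k$.
\end{proof}

\section{Integrable systems on sums of elliptic surfaces}\label{sec:sums}

\subsection{The construction}\label{sec:construction}

We start from the almost toric fibration of
$E(1)=\CM P^2\#9\overline{\CM P}{}^2$ described in \cite{Sy,LS}. It is
obtained from the momentum triangle of $\CM P^2$ by nine almost toric
blow-ups and three nodal trades. We take all sizes to be integers, so
that there is a prequantum bundle. The base is a closed disc. There
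are twelve focus-focus fibers, with one critical point each. The other
critical points are transversally elliptic and form the preimage $T$
of the boundary. The surface $T$ is a symplectic torus of square zero,
and smoothly it is a regular fiber of the elliptic fibration of
$E(1)$. It has a neighborhood $T\times\{r'<\varepsilon\}$ in which
\[
\omega=a\,dt\wedge d\theta+dr'\wedge d\varphi'
\]
and the fibration is given by $(t,r')$. Here $a>0$ is a constant,
$(t,\theta)\in\T^2$ are coordinates on $T$, and
$\sqrt{2r'}e^{i\varphi'}$ is a coordinate on the normal disc.

Let $Z$ be the complement of an open tubular neighborhood of $T$. We
recall that the complement of a regular fiber in $E(n)$ is simply
connected, and that every orientation preserving diffeomorphism of
$\partial Z$ extends to $Z$ \cite[Sections 3.1 and 8.3]{GS}.

Let $\Sigma$ be a closed connected surface with an area form of total
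area in $2\pi\ZM$. Choose a nonempty finite set of points $p_i$, and
disjoint discs $\{r<\varepsilon\}$ around them, in which the form is
$dr\wedge d\varphi$. We decrease $\varepsilon$ whenever needed. Take
one copy of $E(1)$ for each point, and form the symplectic sum $X$ of
these copies with $T\times\Sigma$ along the tori $T\times\{p_i\}$.
Explicitly, we remove the tori from both sides and insert necks
\[
T\times S^1_\varphi\times(-\varepsilon,\varepsilon)_r,\qquad
\omega=a\,dt\wedge d\theta+dr\wedge d\varphi.
\]
The part $r>0$ of a neck is identified with its counterpart in
$T\times\Sigma$, and the part $r<0$ with its counterpart in $E(1)$ by
$(r',\varphi')=(-r,-\varphi)$.

Near $T$, the prequantum bundle of $E(1)$ is the product of a bundle
$L_T\to T$ with the trivial bundle with connection $d-ir'd\varphi'$.
On $T\times\Sigma$, use the product of $L_T$ with a prequantum bundle
of $\Sigma$. Since $r'd\varphi'=r\,d\varphi$, these glue to a
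prequantum bundle on $X$.

Let $(H_t)_{t\in S^1}$ be a smooth loop of Morse functions on
$\Sigma$, all equal to $r$ on the discs. Define
\begin{equation}\label{eq:F}
F=e^{H_t+it}\ \text{ on }T\times(\Sigma\setminus\{p_i\}_i),\qquad
F=e^{r+it}\ \text{ on the necks}.
\end{equation}
On each copy of $E(1)\setminus T$, let $F$ be the almost toric
projection, followed by a diffeomorphism of the base onto the unit disc
which equals $(t,r')\mapsto e^{-r'+it}$ for $r'<\varepsilon$.

\begin{lemm}\label{lemm:system}
The map $F:X\to\CM$ is a non-degenerate, locally symmetric integrable
system.
\end{lemm}

\begin{proof}
On the saturated open set where \eqref{eq:F} applies, $F$ is the pair
$(at,H)$ followed by a local diffeomorphism, with $H=r$ on the necks.
The circle valued function $at$ generates the translations in
$\theta$, which preserve $H$. The critical points there have rank one,
and their transverse part is the Hessian of $H_t$ at a critical point.
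They are therefore elliptic or hyperbolic. The remaining singular
leaves are the focus-focus leaves in the copies of $E(1)$.
\end{proof}

Suppose that $0<t_1<\dots<t_s<2\pi$, that $H_t$ is independent of $t$
near each $t_l$, and that $\gamma_l$ is a regular level circle of
$H_{t_l}$ which avoids the discs. Let $n_1,\dots,n_s\in\ZM$. By
Lemma~\ref{lemm:twist}, surgeries along the tori
$\{t_l\}\times S^1_\theta\times\gamma_l$ replace $T\times\Sigma$ by
$S^1_\theta\times Y_\phi$, where $Y_\phi$ is the mapping torus of
\[
\phi=\tau_{\gamma_s}^{n_s}\circ\dots\circ\tau_{\gamma_1}^{n_1}.
\]
Call the resulting closed manifold $X_\phi$. By
Theorem~\ref{theo:surgery}, \emph{as the integers $n_l$ vary, the
systems on the manifolds $X_\phi$ form an isospectral family}.

Let $\ell_i\subset Y_\phi$ be the circle traced by $p_i$. Each copy of
$Z$ is simply connected, so it kills the $\theta$-circle, the circle
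$\ell_i$ and the meridian of $\ell_i$. Van Kampen's theorem gives
\begin{equation}\label{eq:pi1}
\pi_1(X_\phi)=\pi_1(Y_\phi)\big/\langle\!\langle\,\ell_i\text{ for all }i\,\rangle\!\rangle .
\end{equation}

\subsection{The smooth structure}

Let $\Sigma=S^2$, with four points $p_1,\dots,p_4$. Let $H_t=h$ be
independent of $t$, with minima at the $p_i$, three saddles on
distinct levels, and one maximum. We arrange that the lowest saddle
joins $p_1$ to $p_2$. A level circle $\gamma$ just above this saddle
separates $\{p_1,p_2\}$ from $\{p_3,p_4\}$. We also choose the four
diffeomorphisms onto the unit disc so that the $48$ focus-focus values
are distinct. Then every fiber of $F$ contains at most one critical
orbit, and surgery preserves this property. Write $X_n=X_\phi$ for
$\phi=\tau_\gamma^n$.

\begin{prop}\label{prop:exotic}
The manifolds $X_n$, $n\geq0$, are simply connected and pairwise non
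diffeomorphic. The manifold $X_0$ is diffeomorphic to $E(4)$, and
$X_n$ is homeomorphic to $E(4)$ if and only if $n$ is even.
\end{prop}

\begin{proof}
\textbf{Step 1. A splitting.} Diffeomorphisms of $\partial Z$ extend,
so the maps used to attach the copies of $Z$ may be replaced by those
of the usual fiber sum. Hence $X_0$ is $E(4)$. For the same reason,
the torus $N=T\times\gamma$ splits $X_0$ into two pieces $X^+,X^-$,
each diffeomorphic to the complement of a neighborhood of a regular
fiber in $E(2)$, the fibers being the tori $T\times\{x\}$.

The mapping torus of $\tau_\gamma^n$ is obtained by cutting
$S^1_t\times\Sigma$ along $S^1_t\times\gamma$, and regluing so that the
$t$-circles of the two sides differ by $\pm n\gamma$. Thus
$X_n=X^+\cup_NX^-$, and the fiber classes $T_\pm$ of the two pieces
satisfy
\begin{equation}\label{eq:fibers}
T_+=T_-+n\Lambda,\qquad \Lambda=[S^1_\theta\times\gamma],
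\end{equation}
for a suitable orientation of $\Lambda$. Both pieces are simply
connected, so $X_n$ is too. Euler characteristic and signature are
additive, so they are those of $E(4)$, namely $48$ and $-32$.

Every loop in $N$ bounds on both sides. This gives a $2$-cycle in
$X_n$ whose intersection number with any $2$-cycle of $N$ is, up to
sign, that of the loop. Hence $H_2(N;\ZM)\to H_2(X_n;\ZM)$ is split
injective. In particular $T_-$ and $\Lambda$ are part of a basis of
$H_2(X_n;\ZM)$.

\smallskip
\noindent\textbf{Step 2. Basic classes.} We view Seiberg--Witten
invariants as elements of the group ring of $H_2$, and use two results
of Taubes \cite[Section 1]{Ta}. First, if a three-torus separates a
four-manifold with $b^+>1$, and some real $2$-class of the manifold
restricts nontrivially to that torus, then the invariant is the
product of the images of the relative invariants of the two pieces.
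Second, the complement of a regular fiber $T$ in $E(q)$ has relative
invariant $\pm(e^T-e^{-T})^{q-1}$. Here $b^+=7$, and the symplectic
class is nonzero on $T_-$. Therefore
\[
SW(X_n)=\pm(e^{T_+}-e^{-T_+})(e^{T_-}-e^{-T_-}).
\]
By \eqref{eq:fibers}, the basic classes of $X_n$ are
\[
\pm(2T_-+n\Lambda)\quad\text{and}\quad\pm n\Lambda .
\]
So zero is a basic class exactly when $n=0$, and for $n\geq1$ the
largest divisibility of a basic class is $n$. A diffeomorphism between
two of these manifolds preserves the orientation, since the signature
is nonzero. It thus preserves basic classes, and hence $n$.

\smallskip
\noindent\textbf{Step 3. Homeomorphism type.} Basic classes are
characteristic. So the intersection form is even if and only if
$n\Lambda$ is divisible by $2$, that is, if and only if $n$ is even.
An indefinite unimodular form is determined by its rank, signature and
parity. Freedman's theorem \cite{Fr} completes the proof.
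\end{proof}

Item 1 of Theorem~\ref{theo:main} follows, with $M_n=X_{2n}$.

\subsection{The fundamental group}

\begin{lemm}\label{lemm:morse}
Any finite sequence of simple closed curves in
$\Sigma\setminus\{p_i\}_i$ can be used as $\gamma_1,\dots,\gamma_s$ in
Section~\ref{sec:construction}, for a suitable loop $(H_t)$.
\end{lemm}

\begin{proof}
Take $\varepsilon$ so small that the curves avoid the discs
$\{r\leq2\varepsilon\}$, and let $\Sigma^0$ be the complement of the
interiors of these discs. Consider the Morse functions on $\Sigma^0$
which are constant on each boundary circle and have positive inward
derivative there. By the theorem of Matveev and Sharko, in the form
given in \cite{Mak}, two such functions with the same number of
critical points of each index are joined by a path of such functions.

Each $\gamma_l$ is a regular level circle of a function $h_l$ of this
kind. Adding cancelling pairs of critical points away from $\gamma_l$,
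we can give all the $h_l$ the same numbers of minima and of maxima,
hence also of saddles. Join them by a smooth loop which equals $h_l$
for $t$ near $t_l$. After adding a large constant, extend the
functions to the discs by functions of $r$ with positive derivative,
equal to $r$ for $r<\varepsilon$.
\end{proof}

\begin{prop}\label{prop:groups}
Let $\Gamma_1,\dots,\Gamma_N$ be finitely presented groups. One can
choose $\Sigma$, the points $p_i$ and the curves $\gamma_l$ so that
each of these groups is $\pi_1(X_\phi)$ for some $(n_1,\dots,n_s)$.
\end{prop}

\begin{proof}
Choose letters $a_1,\dots,a_g$ and a finite list of words in them, so
that each of the groups is presented by these letters and a sublist of
the words. Superfluous letters are killed by words of length one. Let
$\Sigma$ have genus $g$, with standard generators $a_i,b_i$ of
$\pi_1(\Sigma)$. Add $b_1,\dots,b_g$ to the list and to every sublist.
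We obtain words $w_1,\dots,w_q$ such that each group is the quotient
of $\pi_1(\Sigma)$ by a sublist. Take points $p_0,\dots,p_q$.

Each standard generator is represented by a simple loop based at $p_i$
and avoiding the other points. Pushing $p_i$ around this loop, in
either direction, is a product of opposite Dehn twists along the two
boundary curves of a thin annulus around it. Let
$\gamma_1,\dots,\gamma_s$ be the sequence of curves needed to push
$p_1$ along $w_1$, then $p_2$ along $w_2$, and so on.

Given a sublist, use the exponents $\pm1$ which perform these pushes
for the words of the sublist, and the exponent $0$ otherwise. Then
$\phi$ is isotopic to the identity of $\Sigma$, so that
$Y_\phi\simeq S^1_t\times\Sigma$. Under this identification $\ell_i$
represents $tw_i$ if $w_i$ is in the sublist, and $t$ otherwise. In
particular $\ell_0$ represents $t$. By \eqref{eq:pi1},
$\pi_1(X_\phi)$ is the quotient of $\pi_1(\Sigma)$ by the sublist.
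\end{proof}

\subsection{Connected fibers}

The Morse function $\cos x+\cos y$ on $\T^2$ has connected level sets.
Take two copies of the torus. Remove a disc around the maximum of the
first and a disc around the minimum of the second, both bounded by
level circles, and glue them along a circle $\gamma$. After adding
constants we obtain a surface $\Sigma$ of genus two with a Morse
function $h$, which has connected level sets and a single minimum
$p_1$. We normalize $h=r$ near $p_1$, and apply
Section~\ref{sec:construction} with this single point and $H_t=h$. All
fibers of $F$ are connected, and this remains true after surgery.

\begin{prop}\label{prop:connected}
Let $\Gamma_n$ be the fundamental group of $X_\phi$ for
$\phi=\tau_\gamma^n$. The groups $\Gamma_p$, for odd primes $p$, are
pairwise non isomorphic.
\end{prop}

\begin{proof}
Write $\pi_1(\Sigma,p_1)=\langle a,b,a',b'\mid[a,b]=[a',b']\rangle$
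and $c=[a,b]$. The twist fixes $a,b$ and conjugates $a',b'$ by
$c^{\pm1}$. By \eqref{eq:pi1}, $\Gamma_n$ is the quotient of
$\pi_1(\Sigma)$ by the relations $[c^n,a']=[c^n,b']=1$.

Let $D_p$ be the dihedral group of order $2p$. Any homomorphism
$\pi_1(\Sigma)\to D_p$ sends $c$ to a rotation, so it factors through
$\Gamma_p$. Now send $a$ and $a'$ to one reflection, and $b$ and $b'$
to one nontrivial rotation. If $p$ does not divide $n$, the image of
$c^n$ is a nontrivial rotation, which does not commute with the image
of $a'$. So this homomorphism does not factor through $\Gamma_n$.
Hence $\Gamma_n$ has strictly fewer homomorphisms to $D_p$ than
$\Gamma_p$ has.
\end{proof}

\section{An example with a circle action}\label{sec:example}

We return to the system $(J,H)$ of Example~\ref{ex:main}. Let $u,v$ be
the classes of the $x$-circle and of the $y$-circle in
$H_1(S^2\times\T^2;\ZM)=\ZM^2$. Near $J=0$ we have $H=\cos x+2\cos y$,
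whose zero set contains a regular circle $\gamma$ of class $u$. Let
$(M_n,F_n)$ be the result of the surgery of Lemma~\ref{lemm:twist}
along $\{J=0\}\times\gamma$. The gluing map is equivariant, so the
first component $J_n$ of $F_n$ still generates an effective circle
action. By Theorem~\ref{theo:surgery}, these systems are isospectral.

\begin{prop}\label{prop:circle}
Each $M_n$ is diffeomorphic to $S^2\times\T^2$. For $n\geq1$, the
leaves in $J_n^{-1}(\{-1,1\})$ which are circles generate a subgroup
of index $n$ in $H_1(M_n;\ZM)$.
\end{prop}

\begin{proof}
By Lemma~\ref{lemm:twist}, $M_n$ is obtained by cutting along a level
of $J$ and regluing by $\tau_\gamma^n$. The twist extends over the
upper part, which is the product of a disc and $\T^2$. This identifies
$M_n$ with $S^2\times\T^2$, so that $F_n=(J,H)$ on the lower part and
$F_n=(J,H\circ\tau_\gamma^{\pm n})$ on the upper part.

At the poles $H=\cos x+\frac12\cos y$. Its regular level circles are
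null-homologous or have class $\pm v$, and the class $v$ occurs. Hence
the circle leaves at $J_n=-1$ generate $\ZM v$, and those at $J_n=1$
generate $\ZM(v\pm nu)$. Together they generate a subgroup of index
$n$.
\end{proof}

This index is invariant under homeomorphisms which preserve $J$ and
the leaves. The proof of Theorem~\ref{theo:main} is complete.

\appendix
\section{Berezin--Toeplitz operators}

We use the metric $\omega(\cdot,j\cdot)$, and denote by $\mathcal D_k$
the spin$^c$ Dirac operator. For large $k$ its kernel $\mathcal H_k$
lies in even degree and has dimension $O(k^2)$. We need the following
facts \cite{MM,Ch}.

\begin{itemize}
\item[(A1)] Berezin--Toeplitz operators form an algebra. The symbol
identifies its quotient by the $\negl$ operators with
$(\Cinf(M)[[\h]],\star)$, and adjoints with complex conjugates. The
product is given by bidifferential operators and satisfies
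$f\star g=fg+O(\h)$. The remainders in the composition formula are
uniform when $f$ and $g$ range in bounded subsets of $\Cinf(M)$.
\item[(A2)] For every small $\eta>0$ there is a Schwartz function
$\chi_\eta$, with Fourier transform supported in $[-\eta,\eta]$, such
that the kernel of $\Pi_k-\chi_\eta(\mathcal D_k)$ is $\negl$ with all
its derivatives. By finite propagation speed, the kernel of $\Pi_k$ is
negligible off the diagonal. Near a point of the diagonal it depends,
modulo $\negl$, only on the germ of $(\omega,j,L)$ at that point.
\end{itemize}

Local symplectomorphisms lift locally to $L$. So (A2) shows that
$\star$ depends only on the germ of $(\omega,j)$, and is invariant
under the local symmetries of this pair.

The next lemma is a local form of Tuynman's relation between
Kostant--Souriau and Toeplitz operators. Suppose that the flow of $J$
preserves $j$ on an open set $V$. Let $\mathcal L_J$ act on
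$\Lambda^{0,\bullet}\otimes L^k$ over $V$ by the Lie derivative along
$X_J$ on the first factor and by the covariant derivative on the
second. Set
\[
K_J=J+\frac1{ik}\mathcal L_J .
\]
This operator is symmetric. Since $ikK_J$ generates the lifted flow,
it commutes with $\mathcal D_k$.

\begin{lemm}\label{lemm:moment}
There is a real symbol $\hat J=J+O(\h)$ on $V$ such that
\[
\hat J\star g-g\star\hat J=\frac{\h}{i}\{J,g\}\qquad\text{for all }g\in\Cinf(V).
\]
It depends only on the germs of $(\omega,j,J)$, hence is invariant
under their local symmetries, and $\widehat{J+c}=\hat J+c$ for
constants $c$. If $V=M$, the restriction of $K_J$ to $\mathcal H_k$ is
a Berezin--Toeplitz operator with symbol $\hat J$.
\end{lemm}

\begin{proof}
Let $\mathbf c$ denote Clifford multiplication and let $(e_a)$ be a
local orthonormal frame. For any vector field $X$,
\[
\mathcal D_k\mathbf c(X)+\mathbf c(X)\mathcal D_k
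=-2\nabla_X+\sum_a\mathbf c(e_a)\mathbf c(\nabla_{e_a}X).
\]
The left hand side vanishes when multiplied on both sides by $\Pi_k$.
Moreover $\mathcal L_J-\nabla_{X_J}$ is an endomorphism of
$\Lambda^{0,\bullet}$. So for real $\chi\in C_c^\infty(V)$,
\[
\Pi_k\chi K_J\chi\Pi_k=\Pi_k(\chi^2J+k^{-1}A)\Pi_k,
\]
where $A$ is an endomorphism of $\Lambda^{0,\bullet}$ independent of
$k$. The kernel of $\Pi_kA\Pi_k$ has the same type of near-diagonal
expansion as when $A$ is a function: one inserts the Taylor expansion
of $A$ between two expansions of $\Pi_k$. By the characterization of
Berezin--Toeplitz operators through their kernels in \cite{MM}, it is
a Berezin--Toeplitz operator.

Define $\hat J$, on the interior of $\{\chi=1\}$, to be the symbol of
the selfadjoint operator $\Pi_k\chi K_J\chi\Pi_k$. By (A2) it depends
only on the local data, and in particular not on $\chi$. By (A2) again,
$K_J$ commutes with $\Pi_k$ modulo $\negl$ on compact subsets of $V$.
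Thus, for $g$ supported in the interior of $\{\chi=1\}$,
\[
[\Pi_k\chi K_J\chi\Pi_k,\Pi_kg\Pi_k]=\Pi_k[K_J,g]\Pi_k+\negl
=\frac1{ik}\Pi_k\{J,g\}\Pi_k+\negl .
\]
This gives the commutation formula, since $\star$ is local. The other
assertions follow from the definition.
\end{proof}

\begin{lemm}\label{lemm:calculus}
Let $a=(a_1,a_2)$ be commuting real symbols on an open set, with
principal symbol $a^0$. The evaluation of polynomials at $a$ extends
to an algebra homomorphism $G\mapsto G(a)=G(a^0)+O(\h)$ on smooth
functions. It respects complex conjugation. Near a point $x$, the
symbol $G(a)$ depends only on the germs of $\star$ and $a$ at $x$, and
on the germ of $G$ at $a^0(x)$.
\end{lemm}

\begin{proof}
Let $G$ be a polynomial, and expand it around $a^0(x)$. The
bidifferential operators defining $\star$ have finite order. So the
coefficient of $\h^\ell$ in the $\star$-monomial $(a-a^0(x))^\beta$
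vanishes at $x$ as soon as $|\beta|$ exceeds some bound $N_\ell$.
Hence the coefficient of $\h^\ell$ in $G(a)$ has the form
\[
\sum_{|\beta|\leq N_\ell}u_{\ell,\beta}\,(\partial^\beta G)(a^0),
\]
with smooth functions $u_{\ell,\beta}$ independent of $G$. Use this
formula to define $G(a)$ for smooth $G$. At a given point and a given
order in $\h$, each required identity involves only a finite jet of
the functions. It holds for polynomials, hence in general.
\end{proof}

\end{document}
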